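\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OPT}{\mathit{OPT}}
\newcommand{\eps}{\epsilon}

\begin{document}

\title{TSP With Existential and Locational Uncertainty:\\ An Approximation Scheme for the A Priori Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the \emph{a priori} Traveling Salesman Problem. Each client is active independently with a given probability. A cyclic ordering of all clients must be fixed in advance, and the goal is to minimize the expected length of the tour through the active clients in that order. The problem dates from the 1980s, and only constant-factor approximations have been known for it, even in the plane. We give a deterministic polynomial-time approximation scheme (PTAS) for Euclidean spaces of fixed dimension and, more generally, for doubling metrics. The activation probabilities are arbitrary, and the exponent in the running time is an absolute constant. The scheme also allows each client to have a random location, drawn from an arbitrary distribution of its own. We show that some restriction on the metric is needed. Unless 3SAT can be solved in time $2^{n^{1-\Omega(1)}}$, the a priori TSP has no $(2-\eps)$-approximation in general metrics, so it is strictly harder to approximate than the metric TSP.
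\end{abstract}

\section{Introduction}

We consider the problem of fixing a route before it is known who must be visited, or where. The input is a finite metric space $(X,d)$ and a set of $n$ clients. Client $i$ is \emph{active} with probability $p_i$, and its location is drawn from a given distribution $\mu_i$ on $X$. All these random choices are independent. We announce a cyclic ordering of the clients and then visit the active ones in that order. We want the expected length of this tour to be as small as possible.

When every location is fixed, this is the \emph{a priori TSP}, or probabilistic TSP, of Jaillet~\cite{jaillet} and Bertsimas, Jaillet and Odoni~\cite{bjo}. When every $p_i$ is $1$, it is the classical TSP with locational uncertainty. Citovsky, Mayer and Mitchell~\cite{cmm} introduced an adversarial counterpart of these stochastic models. They obtained a $3$-approximation in general metrics and a PTAS for disjoint unit disks. Their work raises the question of how much geometry helps in routing under uncertainty. For the a priori TSP, to our knowledge, no approximation scheme was known even in the plane, nor was it known whether the problem is harder to approximate than the ordinary TSP in any setting.

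A simple example shows that one cannot ignore the uncertainty and use a shortest tour. Place the clients on an $m\times m$ unit grid, with $m$ even and $p_i=1/m$. One shortest tour snakes through the rows and returns along the first column. Its expected length is $\Theta(m^2)$, since a typical row has a few active clients in random positions. If we instead sweep horizontal strips of height $\sqrt m$ column by column, the expected length is $O(m^{3/2})$. A good ordering may therefore zigzag heavily, and its cost depends on pairs of clients that are far apart in the order. Both features obstruct the usual geometric dynamic programs.

In this paper we give a deterministic $(1+\eps)$-approximation for the general model above (Theorem~\ref{thm:main}). It runs in time $f(\eps,\lambda)N^{O(1)}$, where $\lambda$ is the doubling constant of $X$ and $N$ is the input size. Nothing is assumed about the probabilities, or about the sizes, shapes and overlaps of the distributions. The main structural step shows that, in a doubling metric, every instance with many expected active clients reduces to one in which all probabilities are bounded below by a constant. For general metrics we rule out every constant ratio below $2$, under the Almost-Exponential Time Hypothesis (Theorem~\ref{thm:hard}). This holds with fixed locations, equal probabilities, and distances $1$ and $2$. The metric TSP, in contrast, has a $3/2$-approximation.

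\subsubsection*{Related Work}

The first constant factors for the a priori TSP are due to Shmoys and Talwar~\cite{st} and Garg et al.~\cite{ggls}. The analysis of~\cite{st} gives ratio $\alpha+2$ from any $\alpha$-approximation for the TSP. With the schemes of Arora~\cite{arora}, Mitchell~\cite{mitchell}, and Bartal, Gottlieb and Krauthgamer~\cite{bgk}, this is $3+\eps$ in Euclidean and doubling metrics. Blauth, Neuwohner, Puhlmann and Vygen~\cite{bnpv} have the best ratios we know of for general metrics, $3.1$ with randomization and $5.9$ without. These algorithms construct a \emph{master route} on some of the clients and serve the others by round trips. It is shown in~\cite{bnpv} that in general metrics the best such solution can cost more than $2.54$ times the optimum.

Van Ee et al.~\cite{ee} consider correlated activations, given by a list of scenarios. Huang and Li~\cite{hl} estimate expected optimal values of geometric problems under existential and under locational uncertainty. Bougeret, Omer and Poss~\cite{bop} extend the adversarial model of~\cite{cmm} to other network problems.

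Several of our tools come from earlier work. We select hubs by a greedy rule in the style of Mettu and Plaxton~\cite{mp}, and serve some clients by round trips as in~\cite{st}. Lemma~\ref{lem:merge} reverses the splitting of clients used in~\cite{bnpv}. Lemma~\ref{lem:districts} combines Baker's shifting~\cite{baker} with standard ball growing. The last stage follows Klein's framework~\cite{klein} of a light spanner, a cheap contraction, and dynamic programming. Our proof of the contraction step adapts the net-respecting paths and the splitting of dense balls from~\cite{bgk,gottlieb}, and the ball separators of Smith and Wormald~\cite{sw}. The hardness proof uses lines with directions on the moment curve, as in Wenger's graphs~\cite{wenger}.

\subsubsection*{Preliminaries}

All input numbers are rational, all $p_i$ are positive, and the distributions are listed explicitly. We write $B(x,r)$ for a closed ball. The metric has \emph{doubling constant} $\lambda\ge2$ if every ball is covered by $\lambda$ balls of half the radius. A subspace then has doubling constant $\lambda^2$. Put $D=\log_2\lambda$. For $R\ge r$, a ball of radius $R$ contains at most $(4R/r)^D$ points at pairwise distances at least $r$. An \emph{$r$-net} of a set is a maximal subset with pairwise distances at least $r$.

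Finite subsets of $\mathbb{R}^m$ have doubling constant $2^{O(m)}$. To make their distances rational, round them up by a factor of at most $1+\eps$ and take shortest paths. This at most squares $\lambda$.

We assume that $M=1/\eps$ is an integer and $M\ge100$. A quantity is \emph{bounded} if it is at most a computable function of $\eps$ and $\lambda$. The notation $O^*(\cdot)$ hides a bounded factor, and $O(\cdot)$ hides an absolute constant.

Let $Y_i\sim\mu_i$ be the location of client $i$, drawn whether or not $i$ is active. For a point $a$ and a client $j\ne i$, put $d(i,a)=\E\, d(Y_i,a)$ and $d(i,j)=\E\, d(Y_i,Y_j)$. The triangle inequality holds among points and distinct clients. Let $\Lambda=\sum_i p_i$. We write $c(\sigma)$ for the expected tour length of an ordering $\sigma$, and $\OPT(I)$ for its minimum in an instance $I$. The symbol $\OPT$ alone always refers to the input instance. We have
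\begin{equation}\label{eq:pairs}
c(\sigma)=\sum_{i\ne j}\pi_{ij}\,d(i,j),\qquad \pi_{ij}=p_ip_j\prod_{k}(1-p_k),
\end{equation}
where the sum is over ordered pairs and $k$ ranges over the clients strictly between $i$ and $j$, going forward from $i$. Both $\sum_j\pi_{ij}$ and $\sum_j\pi_{ji}$ equal the probability $\pi_i$ that $i$ and some other client are active. This number is at most $p_i$ and does not depend on $\sigma$.

Let $U_i$ and $V_i$ be the locations of the last active client before $i$ and the first active client after $i$, excluding $i$ itself. They are independent of the activity and the location of $i$. If no other client is active, we read distances to $U_i$ and $V_i$ as zero. With $g_i=\E\,d(Y_i,V_i)$,
\begin{equation}\label{eq:next}
c(\sigma)=\sum_i p_ig_i=\sum_i p_i\,\E\,d(U_i,Y_i).
\end{equation}

We often use two consequences of the triangle inequality. Deleting a point never lengthens a tour. Inserting points $y_1,\dots,y_m$, in any order, into a gap next to a point $v$ lengthens the tour by at most $2\sum_t d(y_t,v)$.

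We say that $I$ \emph{reduces to $I'$ with loss $x$} if $\OPT(I')\le\OPT(I)+x$ and every ordering $\sigma'$ of $I'$ can be converted in polynomial time to an ordering $\sigma$ of $I$ with
\[
c_I(\sigma)-\OPT(I)\le c_{I'}(\sigma')-\OPT(I')+x .
\]
Losses add when reductions are composed. To prove a loss of $x_1+x_2$, with $x_1,x_2\geq0$, it suffices to find $K\ge0$ such that $\OPT(I')+K\le\OPT(I)+x_1$ and $c_I(\sigma)\le c_{I'}(\sigma')+K+x_2$.

\begin{lemma}\label{lem:merge}
Let $A$ be a group of clients with a common distribution $\mu$ and total probability $q$. Replace $A$ by one client with distribution $\mu$ and probability $1-\prod_{i\in A}(1-p_i)$. This is a reduction with loss $2q^2d(i,a)$, for any $i\in A$ and $a\in X$.
\end{lemma}

\begin{proof}
We first show that the optimum does not increase. By induction, assume $A=\{i,j\}$. Fix an ordering and let $c_0$ be its cost without $i$ and $j$. Let $b_i$ be the expected increase from adding to that tour an active client with distribution $\mu$ at the position of $i$, and define $b_j$ likewise. Given any activity pattern of $\{i,j\}$ in which one of them is active, the expected length is at least $c_0+\min(b_i,b_j)$. Hence placing the merged client at the better position does not increase the cost.

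Conversely, list the members of $A$ consecutively in place of the merged client. Couple the instances so that the merged client is the first active member. Each further active member costs at most twice its distance to the first, which is at most $4d(i,a)$ in expectation. The expected number of further active members is at most the expected number of active pairs, which is at most $q^2/2$.
\end{proof}

\begin{lemma}\label{lem:round}
Let $0<\delta\le1/2$. Give each client a point $a_i$ and a scale $\ell_i\ge d(i,a_i)$, and let $W=\sum_ip_i\ell_i$. For each scale $\ell>0$ fix a $\delta\ell$-net $X_\ell$ of $X$. There is an integer $Q=Q(\delta,\lambda)$ such that, with loss $O(\delta)(\OPT(I)+W)$, we can change the distributions of the clients with $\ell_i>0$ so that
\begin{enumerate}
\item[(a)] $\mu_i$ is supported on $X_{\ell_i}\cap B(a_i,2\ell_i/\delta)$ and its probabilities are multiples of $1/Q$;
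\item[(b)] $d(i,a_i)\le2\ell_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Say that $i$ \emph{strays} if $d(Y_i,a_i)>\ell_i/\delta$. This has probability at most $\delta$. Let $Y_i'=a_i$ if $i$ strays and $Y'_i=Y_i$ otherwise, and let $t_i=\E\,d(Y_i,Y_i')$. For $i\ne j$, consider
\[
e_{ij}=d(Y_i,Y_i')+d(Y_i',Y_j')+d(Y_j',Y_j)-d(Y_i,Y_j)\ge0 .
\]
It is zero if neither client strays. Suppose $i$ strays, and let $Z=d(a_i,a_j)+d(a_j,Y_j)$. The two middle terms sum to at most $Z$, and the first term exceeds $d(Y_i,Y_j)$ by at most $Z$. So $e_{ij}\le2Z$. The variable $Z$ is independent of $Y_i$, and $\E Z\le d(i,j)+\ell_i+2\ell_j$. Adding the symmetric case gives $\E\, e_{ij}\le4\delta\, d(i,j)+6\delta(\ell_i+\ell_j)$.

Now move $Y_i'$ to its nearest point of $X_{\ell_i}$. This point lies in $B(a_i,2\ell_i/\delta)$, which contains at most $m=m(\delta,\lambda)$ net points. Round their probabilities to multiples of $1/Q$, with $Q=\lceil4m/\delta^2\rceil$, by moving mass at most $m/Q$ among them. The two steps move $Y_i'$ by at most $2\delta\ell_i$ in expectation, so (a) and (b) hold. The new expected distances $d'$ satisfy
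\[
-2\delta(\ell_i+\ell_j)\le d'(i,j)+t_i+t_j-d(i,j)\le4\delta\,d(i,j)+8\delta(\ell_i+\ell_j).
\]
Multiply by $\pi_{ij}$ and sum. With $K=2\sum_i\pi_it_i$, which does not depend on the ordering, the new cost $c'$ satisfies $-4\delta W\le c'(\sigma)+K-c(\sigma)\le4\delta\, c(\sigma)+16\delta W$.
\end{proof}

\section{Hardness of $(2-\eps)$-Approximation in a Metric Space}

We start with general metrics, where the difficulty is that a good ordering must keep many mutually close clients together. The \emph{Almost-Exponential Time Hypothesis} (Almost-ETH) states that for no constant $\gamma>0$ can 3SAT on $n$ variables be solved in time $O(2^{n^{1-\gamma}})$. As explained in~\cite{manurangsi}, it is not affected by the recent refutation of the stronger ETH.

\begin{theorem}[Manurangsi~\cite{manurangsi}]\label{thm:dks}
Assume Almost-ETH. Given an $n$-vertex graph $G$ and an integer $k\le n$, no polynomial-time algorithm distinguishes the case that $G$ has a $k$-clique from the case that every $k$ vertices span at most $\rho\binom k2$ edges, where $\rho=2^{-\sqrt{\log_2 n}}$.
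\end{theorem}

Fix $\eps$. Cliques of constant size can be found by enumeration, so we may assume that $k$ and $1/\rho$ are large in terms of $\eps$. Choose a prime $q\in[n,2n]$. Add isolated vertices to $G$ and identify its vertex set with $\F_q$. For $t\in\F_q$ let $v_t=(1,t,t^2,t^3)$. Any four of these vectors are linearly independent.

Define a graph $G^*$ on $\F_q^4$ by placing a shifted copy of $G$ on each line with direction $v_t$. That is, join $x$ and $y$ if, for some $t$, the vector $y-x$ is a nonzero multiple of $v_t$ and the vertices $x_1-t$ and $y_1-t$ are adjacent in $G$. Let adjacent points have distance $1$ and other distinct points distance $2$. Put a client at each of the $N=q^4$ points, active with probability $p=1/(\eps^2k)$.

\begin{lemma}\label{lem:yes}
If $G$ has a $k$-clique, then $\OPT\le(1+2\eps)pN$.
\end{lemma}

\begin{proof}
Let $C$ be the clique. We cover most of $\F_q$ greedily. While more than $\eps q$ elements are uncovered, averaging gives a translate $C+t$ with at least $\eps k$ uncovered elements. Let $C_t$ be the set of these elements and mark them covered. On each line with direction $v_t$, the points with first coordinate in $C_t$ form a clique of $G^*$. We obtain disjoint cliques of size at least $\eps k$ that cover all but $\eps N$ points.

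List the cliques one after another, followed by the uncovered points. An edge of length $2$ in the realized tour starts at the last active client of a clique or at an uncovered client. The expected length is therefore at most $pN+N/(\eps k)+\eps pN=(1+2\eps)pN$.
\end{proof}

\begin{lemma}\label{lem:no}
If every $k$ vertices of $G$ span at most $\rho\binom k2$ edges, then $\OPT\ge2(1-3\eps)pN$.
\end{lemma}

\begin{proof}
Let $S$ be a set of $k$ points, spanning $e(S)$ edges of $G^*$. We count the two-edge paths $x,z,y$ in $S$. If the two edges have different directions, then $y-x=\alpha v_s+\beta v_t$ with $s\ne t$ and $\alpha,\beta\ne0$. By linear independence this expression is unique up to the order of its terms. So each pair $\{x,y\}$ has at most two such paths, and there are at most $k^2$ in all.

Every other path lies on a line with some direction $v_t$. If the line has $m\ge2$ points of $S$, they span at most $\frac12\min(m^2,\rho k^2)\le\frac12\sqrt\rho\,km$ edges, and hence at most $\frac12\sqrt\rho\,km^2$ two-edge paths. Two points lie on only one line, so the sum of $m^2$ over these lines is at most $2k^2$. This gives at most $\sqrt\rho\,k^3$ further paths. Thus the squared degrees in $G^*[S]$ sum to at most $3k^2+2\sqrt\rho\,k^3$. By Cauchy--Schwarz, $4e(S)^2\le3k^3+2\sqrt\rho\,k^4$, and so $e(S)\le\eps^3k^2$.

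Fix an ordering. Call a pair $(x,y)$ \emph{close} if $y$ is at most $k/2$ positions after $x$. A close pair lies in at least $k/2$ of the $N$ windows of $k$ consecutive clients. Hence at most $2\eps^3kN$ close pairs are edges of $G^*$. The expected number of these with both ends active is at most $2\eps^3kp^2N=2\eps pN$. An active client forms a close pair with its active successor with probability at least $1-e^{-p\lfloor k/2\rfloor}\ge1-\eps$. So the expected number of tour edges of length $2$ is at least $(1-3\eps)pN$.
\end{proof}

The cost of an ordering can be computed from~\eqref{eq:pairs}. Theorem~\ref{thm:dks} and the two lemmas therefore give the following.

\begin{theorem}\label{thm:hard}
Assume Almost-ETH. For every $\eps>0$, the a priori TSP has no polynomial-time $(2-\eps)$-approximation, even with fixed locations, equal probabilities, and distances $1$ and $2$.
\end{theorem}

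For these instances the bound is tight, since every ordering is a $2$-approximation.

\section{Instances With Few Active Clients}

From now on $X$ has doubling constant $\lambda$. Our main algorithm adds points that are always visited, which is too expensive if there is a fair chance that nobody is active. This section handles the case $\Lambda\le M^2$ by reducing it to a bounded number of clients. Let client $1$ have the largest probability, and put $\Lambda'=\Lambda-p_1$ and $\Phi=\sum_{i\ne j}p_ip_j\,d(i,j)$.

\begin{lemma}\label{lem:phi}
Every ordering satisfies $(1-2\Lambda')\Phi\le c(\sigma)\le\Phi$ and $c(\sigma)\ge\Phi/(\Lambda+2)^2$.
\end{lemma}

\begin{proof}
We have $p_ip_j\ge\pi_{ij}\ge p_ip_j(1-\sum_{k\ne i,j}p_k)$. Hence
\[
0\le\Phi-c(\sigma)\le\Lambda'\Phi+p_1\sum_{i,j\ne1}p_ip_j\bigl(d(i,1)+d(1,j)\bigr)\le2\Lambda'\Phi .
\]
A tour through a nonempty active set $A$ is at least as long as each distance within $A$. So its length is at least $|A|^{-2}\sum_{i\ne j\in A}d(Y_i,Y_j)$. Given that $i$ and $j$ are active, $|A|$ has mean at most $\Lambda+2$ and is independent of the locations. Jensen's inequality gives the last bound.
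\end{proof}

\begin{theorem}\label{thm:few}
If $\Lambda\le M^2$, an ordering of cost $(1+O(\eps))\OPT$ can be found in time $O^*(N^{O(1)})$, where $N$ is the input size.
\end{theorem}

\begin{proof}
If $\Lambda'\le\eps$, every ordering suffices, by Lemma~\ref{lem:phi}. Assume $\Lambda'>\eps$, and let $a\in X$ minimize $R=\sum_ip_i\,d(i,a)$. If $R=0$, every ordering has cost zero, so assume $R>0$.

To bound $R$, let $\tilde Y_j$ be an independent copy of $Y_j$, and compare $a$ with $\tilde Y_j$ for a client $j$ chosen with probability $p_j/\Lambda$. This gives $\Lambda R\le\Phi+\sum_ip_i^2\,\E\,d(Y_i,\tilde Y_i)$. For every $j\ne i$ we have $\E\,d(Y_i,\tilde Y_i)\le2d(i,j)$, so by averaging $\E\,d(Y_i,\tilde Y_i)\le(2/\Lambda')\sum_{j\ne i}p_j\,d(i,j)$. Therefore $R\le3\Phi/\Lambda'=O(\eps^{-5})\OPT$.

Let $\delta=\eps^8$ and $\ell=R/\delta$. Delete the clients with $d(i,a)>\ell$, whose total probability is at most $\delta$. To bound the loss, fix any ordering. Let $A$ and $B$ be the sets of active retained and active deleted clients, and let $s(A)$ and $s(B)$ be the sums of their realized distances to $a$. Let $\Delta$ be the amount by which $B$ lengthens the tour through $A$. If $B$ is empty, or if $|B|=1$ and $A$ is empty, then $\Delta=0$. If $|B|=1$ and $A$ is nonempty, then $|\Delta-2s(B)|\le4s(A)$ by the triangle inequality. In all cases $0\le\Delta\le2s(A)+2s(B)$. Thus
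\[
\bigl|\Delta-2s(B)\mathbf 1_{A\ne\emptyset}\bigr|\le4s(A)\mathbf 1_{B\ne\emptyset}+2s(B)\mathbf 1_{|B|\ge2}.
\]
By independence, the right side has expectation at most $6\delta R$. The number $K=\E[2s(B)\mathbf 1_{A\ne\emptyset}]$ does not depend on the ordering. So the deletion has loss $12\delta R$, wherever the deleted clients are put back.

Apply Lemma~\ref{lem:round} with $a_i=a$, $\ell_i=\ell$ and accuracy $\delta^2$. The loss is $O(\delta^2\OPT+\delta\Lambda R)$, and a bounded number of distributions remain. For each distribution, split the clients with $p_i<\delta^2$ into groups of total probability in $[\delta^2,2\delta^2)$ and at most one smaller group. Merging the groups by Lemma~\ref{lem:merge} has loss at most $8\delta^2\Lambda\ell=8\delta\Lambda R$. The total loss is $O(\eps)\OPT$. The number of clients is now bounded, and we try all orderings.
\end{proof}

\section{PTAS for Arbitrary Distributions in a Doubling Metric}

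In this section $\Lambda>M^2$. We first add a sparse set of \emph{hubs}, points that are always visited. The expected distance to a hub gives each client a scale, and at its scale the client has one of a locally bounded number of types. Clients of the same type are merged until their probability reaches a constant.

The main difficulty is the set of clients left over. Each type leaves little probability, but there are many scales, and together the leftovers may account for most of $\OPT$. We prove that round trips from the hubs serve them almost optimally. Once they are removed, a near-optimal ordering can be cut into short pieces that interact only within districts of bounded size. The pieces are then chosen by integer programming in bounded dimension and joined by dynamic programming.

\subsection{Hubs}

\begin{lemma}\label{lem:hubs}
In polynomial time we can find a nonempty set $H\subseteq X$ with the following properties. Adding an always-active client at each point of $H$ is a reduction with loss $O(\eps)\OPT$, and
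\[
\sum_ip_i\min_{h\in H}d(i,h)\le24M^2\,\OPT .
\]
\end{lemma}

\begin{proof}
For $a\in X$, let $r(a)$ be the least radius for which $A(a)=\{i:d(i,a)\le r(a)\}$ has total probability at least $M$. Let $a_i\in X$ minimize $d(i,a_i)$, and put $\rho_i=\max\{d(i,a_i),\,r(a_i)/2\}$. We first show that
\begin{equation}\label{eq:rho}
\sum_ip_i\rho_i\le8M\,\OPT .
\end{equation}
For $j\ne i$, the choice of $a_i$ gives $d(i,j)\ge d(i,a_i)$, and hence $d(j,a_i)\le2d(i,j)$. Call $j\neq i$ \emph{near} to $i$ if $d(j,a_i)<r(a_i)$, and \emph{far} otherwise. A far client has $d(i,j)\ge\rho_i$. The near clients have total probability below $M$, so the far clients have total probability at least $1$. With probability at least $\frac12(1-1/e)\ge\frac14$, fewer than $2M$ near clients are active and some far client is active. This event is independent of the activity of $i$.

Fix an optimal ordering and condition on the active set. If $i$ is active and its event occurs, the tour goes from $i$ to a far client in at most $2M$ edges, whose expected lengths sum to at least $\rho_i$. Each edge is counted for at most $2M$ clients. Taking expectations gives~\eqref{eq:rho}.

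Scan $X$ in nondecreasing order of $r$, and add $a$ to $H$ unless an earlier hub lies in $B(a,Mr(a))$. Then $d(a,H)\le Mr(a)$ for all $a$. Hence $\min_hd(i,h)\le d(i,a_i)+Mr(a_i)\le3M\rho_i$, which proves the stated inequality. Distinct hubs satisfy $d(h,h')>M\max\{r(h),r(h')\}$. In particular, the sets $A(h)$ are disjoint.

Let $\OPT'\geq\OPT$ be the optimum with the hubs added. If $|H|\ge2$, any tour through $H$ leaves each hub $h$ by an edge longer than $Mr(h)$. If $|H|=1$, the hub minimizes $r$, and~\eqref{eq:rho} gives $r(h)\le16M\,\OPT/\Lambda$. In both cases $\sum_hr(h)\le16\,\OPT'/M$.

In the optimal ordering of the input, insert each hub $h$ just after the client $i(h)\in A(h)$ with the smallest $g_i$. By~\eqref{eq:next} and disjointness, $\sum_hg_{i(h)}\le\OPT/M$. Suppose some original client is active, and write $i=i(h)$. The next active original client after $h$ is at $V_i$, or at $Y_i$ if only $i$ is active. So $h$ adds at most $2d(h,Y_i)+2d(Y_i,V_i)$ to the tour. The probability that no original client is active is at most $e^{-\Lambda}$, and the tour in that outcome is no longer than in any other. Consequently
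\[
(1-e^{-\Lambda})\,\OPT'\le\OPT+2\sum_h\bigl(r(h)+g_{i(h)}\bigr)\le(1+2\eps)\OPT+32\eps\,\OPT' .
\]
Thus $\OPT'\le(1+O(\eps))\OPT$. To convert an ordering back, delete the hubs.
\end{proof}

From here on, ``client'' means a client other than a hub.

\subsection{Discretization and the Removal of Small Probabilities}

A client with $\min_hd(i,h)=0$ can be put next to a hub at no cost, so we delete it. For every other client let $a_i$ be a hub minimizing $d(i,a_i)$, and let $\ell_i$ be the power of two in $[d(i,a_i),2d(i,a_i))$. Then
\[
W:=\sum_ip_i\ell_i\le48M^2\,\OPT .
\]
Apply Lemma~\ref{lem:round} with $\delta=\eps^3$, giving the hubs scale zero. The loss is $O(\eps)\OPT$. All expected distances now refer to the new distributions.

The \emph{type} of a client consists of its scale and its distribution. For each type that occurs, take the hub $a_i$ of one of its clients as the \emph{home} of the type. Let $z_i$ be the home of the type of $i$. Lemma~\ref{lem:round} gives two properties:
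\begin{description}
\item[(P1)] Every client has $d(i,z_i)\le2\ell_i$.
\item[(P2)] A ball of radius $\ell$ contains the homes of a bounded number of types of scale $\ell$. Hence, for $L\ge1$, a ball of radius $L\ell$ contains the homes of $O^*(L^D)$ such types.
\end{description}
Indeed, the distributions in (P2) are all supported on one set of boundedly many points of $X_\ell$, and their probabilities are multiples of $1/Q$.

\begin{lemma}\label{lem:rare}
For each $\gamma\in(0,1)$ there is a number $C\ge1$, depending only on $\gamma$, $\eps$ and $\lambda$, with the following property. Let $I$ consist of the hubs and of clients that satisfy (P1), (P2) and $\sum_ip_i\ell_i\le W$. Let $L$ be a set of clients whose total probability within each type is at most $\tau\le1/2$. Then deleting $L$ is a reduction with loss $O(\sqrt\gamma+C\tau)(\OPT(I)+W)$.
\end{lemma}

\begin{proof}
Let $s_i=\min_{h\in H}d(i,h)\le2\ell_i$ and $K=2\sum_{i\in L}p_is_i\le4W$. Putting each client of $L$ back just after its best hub adds at most $K$ to the cost of any ordering. It remains to show that deleting $L$ from an optimal ordering saves almost $K$.

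Fix an optimal ordering of $I$. For $t\in[0,1]$, let $c(t)$ be its cost when the probabilities of the clients in $L$ are multiplied by $t$, and let $\E_t$ denote expectation in that instance. The function $c(t)$ is a nondecreasing polynomial, with $c(1)=\OPT(I)$ and $c(0)\ge\OPT(I\setminus L)$. Since the hubs are always active, $U_i$ and $V_i$ always exist. For points $u,v$, define
\[
e_i(u,v)=2s_i-\bigl(d(i,u)+d(i,v)-d(u,v)\bigr).
\]
This is the saving from visiting $i$ between $u$ and $v$ instead of by a round trip. The cost is multilinear in the probabilities, so
\begin{equation}\label{eq:derivative}
c'(t)=K-\sum_{i\in L}p_i\,\E_t\,e_i(U_i,V_i).
\end{equation}

Let $w(u,v)=d(u,v)+d(u,H)$. From $s_i\le d(i,u)+d(u,H)$ and $d(i,v)\ge d(i,u)-d(u,v)$ we get $e_i(u,v)\le2w(u,v)$. Also $e_i(u,v)\le2s_i\le4\ell_i$. Say that $i$ \emph{fits} $(u,v)$ if
\[
w(u,v)>\gamma\ell_i\qquad\text{and}\qquad d(i,u)+d(i,v)<\ell_i/\gamma .
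\]
If the first condition fails, then $e_i\le2\gamma\ell_i$. If the second fails, then $e_i\le4\gamma(d(i,u)+d(i,v))$. Hence
\begin{equation}\label{eq:saving}
e_i(u,v)\le2\gamma\ell_i+4\gamma\bigl(d(i,u)+d(i,v)\bigr)+2w(u,v)\mathbf 1[i\text{ fits }(u,v)].
\end{equation}

Few clients fit a given pair. If $i$ fits $(u,v)$, then $d(u,v)<\ell_i/\gamma$ and $d(u,z_i)\le d(i,u)+2\ell_i\le3\ell_i/\gamma$. So $\gamma w(u,v)/4<\ell_i<w(u,v)/\gamma$, which leaves $O(\log(2/\gamma))$ possible scales. At each scale $\ell$ the home must lie in $B(u,3\ell/\gamma)$. By (P2), the clients that fit $(u,v)$ belong to at most $C=C(\gamma,\eps,\lambda)$ types. Those in $L$ have total probability at most $C\tau$.

Client $i\in L$ is inactive with probability at least $1/2$, independently of $(U_i,V_i)$. When it is inactive, $(U_i,V_i)$ is an edge of the realized tour; a one-point tour has one edge, a loop. Grouping the inactive clients by this edge gives
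\[
\sum_{i\in L}p_i\,\E_t\Bigl[w(U_i,V_i)\mathbf 1[i\text{ fits }(U_i,V_i)]\Bigr]
\le2C\tau\,\E_t\sum_{\text{edges }(u,v)}w(u,v)\le2C\tau\bigl(c(t)+2W\bigr).
\]
The last step uses (P1) to bound the distances from the active clients to $H$. Moreover,~\eqref{eq:next} gives $\sum_{i\in L}tp_i\,\E_t[d(i,U_i)+d(i,V_i)]\le2c(t)$. Substituting these bounds into~\eqref{eq:saving} and~\eqref{eq:derivative}, we find for $t\ge\sqrt\gamma$ that
\[
c'(t)\ge K-2\gamma W-8\sqrt\gamma\,\OPT(I)-4C\tau\bigl(\OPT(I)+2W\bigr).
\]
Integrate over $[\sqrt\gamma,1]$ and use $K\le4W$. The result is
\[
\OPT(I)-\OPT(I\setminus L)\ge c(1)-c(\sqrt\gamma)\ge K-O(\sqrt\gamma+C\tau)\bigl(\OPT(I)+W\bigr).\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:regular}
The input reduces, with loss $O(\eps)\OPT$, to an instance $J$ of hubs and typed clients that satisfies (P1), (P2) and the following:
\begin{description}
\item[(P3)] Clients of the same type have the same scale, home, distribution and probability. The numbers $1/p_i$ are bounded, and $S:=\sum_i\ell_i=O^*(\OPT)$.
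\end{description}
\end{theorem}

\begin{proof}
Let $\gamma=\eps^6$, take $C$ from Lemma~\ref{lem:rare}, and let $\tau=1/\lceil C/\eps^3\rceil$. Within each type, collect the clients with $p_i<\tau$ into groups of total probability in $[\tau,2\tau)$, leaving over total probability less than $\tau$. Merge each group by Lemma~\ref{lem:merge}. By (P1) the loss is at most $8\tau W$. The sum $\sum_ip_i\ell_i$ does not increase, and every merged client has probability at least $1-e^{-\tau}\ge\tau/2$. Delete the leftover clients by Lemma~\ref{lem:rare}. The loss is $O(\eps^3)(\OPT+W)=O(\eps)\OPT$. Now all $p_i\ge\tau/2$, so $S\le2W/\tau$.

Finally, round each probability up to a multiple of $\tau^2$. No ordering becomes cheaper, and by~\eqref{eq:pairs} no cost grows by more than a factor $(1+2\tau)^2$. Split each type according to the rounded probabilities. This multiplies the bound in (P2) by at most $\tau^{-2}$.
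\end{proof}

We discard types that have no clients. It remains to find an ordering of $J$ of cost $\OPT(J)+O(\eps)\OPT$. Note that $\OPT(J)=O(\OPT)$.

\subsection{A Structure Theorem for Local Plans}

A \emph{block} is a sequence $(a,i_1,\dots,i_m,b)$ of $m\geq 0$ distinct clients between two hubs $a$ and $b$, which may be equal. Its cost is the expected length of the path from $a$ to $b$ through its active clients, in order. Reversing a block does not change its cost. A block without clients is a \emph{link}.

A \emph{plan} is a multiset of blocks that contains every client exactly once, such that the multigraph on $H$ with one edge $ab$ per block is connected and has even degrees. Its cost is the sum of the costs of its blocks. Following an Euler tour and skipping repeated hubs turns a plan into an ordering of $J$ of no greater cost.

Let $\beta<1$ be a power of two, to be fixed below. Two types with scales $\ell,\ell'$ and homes $z,z'$ are \emph{adjacent} if
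\[
d(z,z')+\max(\ell,\ell')\le\min(\ell,\ell')/\beta .
\]
The \emph{weight} of a type is the sum of the scales of its clients, so the total weight is $S$.

\begin{lemma}\label{lem:districts}
In polynomial time we can partition the types into \emph{districts}, each connected under adjacency and of size at most a function of $\eps$, $\lambda$ and $\beta$. Some districts consist of a single type marked \emph{exceptional}. The exceptional types have total weight at most $\beta S$, and any two adjacent types that are not exceptional lie in the same district.
\end{lemma}

\begin{proof}
Put a type of scale $\ell$ in layer $\lfloor\log_{1/\beta}\ell\rfloor$. The layers of adjacent types differ by at most one. Take the lightest residue class of layers modulo $2/\beta$, mark its types exceptional, and remove them. Their weight is at most $\beta S/2$. In each remaining connected component the scales differ by a factor that depends only on $\beta$. By (P2), the number of remaining types within $j$ adjacency steps of a given one is at most $C'(j+1)^D$, where $C'=C'(\eps,\lambda,\beta)$.

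Choose the heaviest remaining type, and let $B_j$ be the set of types within $j$ steps of it in the remaining graph. The weight of $B_j$ is at most $C'(j+1)^D$ times that of $B_0$, so it cannot keep growing geometrically. Thus, for some $j$ bounded in terms of $C'$, $D$ and $\beta$, the weight of $B_{j+1}$ is at most $1+\beta/2$ times that of $B_j$. Make $B_j$ a district, mark the types of $B_{j+1}\setminus B_j$ exceptional, remove $B_{j+1}$, and repeat. These rounds mark total weight at most $\beta S/2$.
\end{proof}

For a type with scale $\ell$ and home $z$, fix a $\beta\ell$-net of $H\cap B(z,\ell/\beta)$ that contains $z$. Its points are the \emph{ports} of the type, and there are at most $(4/\beta^2)^D$ of them. The ports of a district are the ports of its types.

We write $|G|$ for the total edge length of a graph $G$ on points of the metric space.

\begin{theorem}[Borradaile, Le and Wulff-Nilsen~\cite{blw}; see also~\cite{gottlieb}]\label{thm:spanner}
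In a metric of doubling dimension $D$, the greedy $(1+\eps)$-spanner has total length at most $\eps^{-O(D)}$ times that of a minimum spanning tree.
\end{theorem}

Let $G_0$ be this spanner for $H$. It joins any two hubs by a path of length at most $1+\eps$ times their distance. Every realized tour of $J$ visits $H$, so $|G_0|=O^*(\OPT)$.

A plan is \emph{$k$-local} if it satisfies two conditions. Its links are edges of $G_0$, each used at most twice. Every other block has at most $k$ clients, all from one district, and both its ends are ports of that district.

\begin{theorem}\label{thm:local}
For suitable bounded values of $k$ and $1/\beta$, the instance $J$ has a $k$-local plan of cost at most $\OPT(J)+O(\eps)\OPT$.
\end{theorem}

\begin{proof}
Fix an optimal ordering of $J$. Let $T$ be the length of the closed walk obtained from it by replacing each client with its home. Let $p_0$ be the lower bound on the probabilities given by (P3). Two consecutive elements of the ordering are both active with probability at least $p_0^2$. By~\eqref{eq:pairs} and (P1), $T\le\OPT(J)/p_0^2+4S$. By~\eqref{eq:next}, $\sum_ig_i\le\OPT(J)/p_0$. Hence
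\[
S+T+\sum_ig_i\le C_0\,\OPT
\]
for a bounded $C_0\geq1$ that does not depend on $k$ or $\beta$. Take $k=\lceil C_0/\eps\rceil$, and let $\beta$ be the largest power of two that is at most $\eps/(kC_0)$. We modify the ordering in four steps.

\emph{Cutting.} Number the clients along the ordering, starting at a hub. Choose a residue class modulo $k$, and insert an always-active copy of $z_i$ just after each client $i$ in the class. This copy adds at most $2\,\E\,d(z_i,V_i)\le4\ell_i+2g_i$ to the cost, where $V_i$ refers to the original ordering. For the best class the total is at most $4\eps\,\OPT$. Cutting at all hubs and copies gives a plan with at most $k$ clients per block.

Define the \emph{size} $\Delta$ of a block $(a,i_1,\dots,i_m,b)$ of this plan as the length of the path $a,z_{i_1},\dots,z_{i_m},b$ plus $\ell_{i_1}+\dots+\ell_{i_m}$. The sizes sum to $T+S$. We keep them fixed in the next two steps.

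\emph{Thinning.} From each block, remove the clients with $\ell_i<\beta\Delta$ and the clients of exceptional type. This does not increase the cost of the block. Give each removed client its own block $(z_i,i,z_i)$, which costs at most $4\ell_i$ and already has the required form. The total increase is at most $4k\beta(T+S)+4\beta S\le8\eps\,\OPT$. Two clients $i,j$ that remain in the same block satisfy
\[
d(z_i,z_j)+\max(\ell_i,\ell_j)\le\Delta\le\min(\ell_i,\ell_j)/\beta .
\]
Their types are equal or adjacent and are not exceptional, so they lie in one district.

\emph{Moving the ends.} If a thinned block still contains a client $i$, its ends $a,b$ lie within $\Delta\le\ell_i/\beta$ of $z_i$. Replace them by the nearest ports $a',b'$ of the type of $i$, and add the links $aa'$ and $b'b$. The result is still a plan. The cost grows by at most $4\beta\ell_i$ for this block, and by at most $4\beta S$ in total.

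\emph{Routing the links.} Replace each link by a shortest path in $G_0$. This multiplies the cost by at most $1+\eps$. While a link is used three or more times, delete two copies of it.
\end{proof}

Let $G$ be the graph on $H$ formed by $G_0$ and a clique on the ports of each district. A district has a bounded number of ports. Since it is connected under adjacency, any two of its ports are within $3/\beta$ times the sum of the scales of its types. Therefore
\begin{equation}\label{eq:light}
|G|\le|G_0|+O^*(S)=O^*(\OPT).
\end{equation}

\subsection{Contraction to Bounded Treewidth}

The \emph{cost} of a partition $\Pi$ of a point set is the sum, over its parts, of the length of a shortest tour through the part. We write $G/\Pi$ for the graph obtained by identifying each part to one vertex. Two tours that share a point can be combined without adding length. So the finest common coarsening of two partitions costs at most the sum of their costs. Splitting off a point as a singleton does not increase the cost.

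\begin{lemma}\label{lem:contract}
Let $G$ be a graph on a finite metric space $X$ with doubling constant $\lambda$, and let $0<\theta\le1/100$. In time polynomial in the input size and $1/\theta$, we can find a partition $\Pi$ of $X$ of cost $O(\theta)|G|$ such that the treewidth of $G/\Pi$ is at most a function of $\theta$ and $\lambda$.
\end{lemma}

\begin{proof}
Assume $|G|>0$, and let $\rho=\theta|G|/|X|^2$. Identify every point with its nearest point in a $\rho$-net. This adds $O(\theta)|G|$ to the cost of the final partition and to the length of the graph. After squaring $\lambda$, we may thus assume that distinct points are at distance at least $\rho$.

Choose nested sets $N_j$, $j\in\mathbb Z$, such that $N_j=X$ when $2^j\le\rho$ and $N_{j+1}$ is a $2^{j+1}$-net of $N_j$. Let $h(x)=\sup\{2^j:x\in N_j\}$. Distinct points satisfy $d(x,y)\ge\min(h(x),h(y))$. Call an edge $xy$ \emph{tame} if $\min(h(x),h(y))\ge\theta\, d(x,y)$, and call a graph tame if all its edges are.

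Each point $x$ has a chain $x_j\in N_j$, with $x_j=x$ for small $j$ and $d(x_j,x_{j+1})<2^{j+1}$. Given $x\ne y$, choose $j$ with $2\theta\, d(x,y)\le2^j<4\theta\, d(x,y)$, and consider the path $x,\dots,x_j,y_j,\dots,y$. Its chain edges are tame and have total length at most $16\theta\, d(x,y)$. Its middle edge has length at most $(1+16\theta)d(x,y)$, so it is tame too. The whole path has length at most $2d(x,y)$.

Replace each edge of $G$ by this path to get a tame graph $G_1$ with $|G_1|\le2|G|$. The components of the chain edges form a partition $\Pi_0$ of cost at most $32\theta|G|$. For any partition $\Pi_1$, let $\Pi$ be its finest common coarsening with $\Pi_0$. Then $G/\Pi$ is a subgraph of $G_1/\Pi$, which is a minor of $G_1/\Pi_1$. So it suffices to prove the lemma for tame graphs.

The \emph{load} of a ball is the total length of the edges with both ends in it. The \emph{boundary} of a set $U$ consists of the points of $U$ that have a neighbor outside $U$.

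\begin{claim}\label{cl:cut}
If $B(x,3r)$ has load at most $mr$ in a tame graph, then some ball $U=B(x,r')$ with $r\le r'\le2r$ has at most $m+(8/\theta)^D$ boundary points.
\end{claim}

\begin{proof}
Choose $r'$ uniformly. An edge of length $l\le r$ leaves $U$ with probability at most $l/r$, and only if it lies in $B(x,3r)$. So for some $r'$ at most $m$ such edges leave $U$. The ends of longer edges have $h\ge\theta r$, and $B(x,2r)$ contains at most $(8/\theta)^D$ such points.
\end{proof}

\begin{claim}\label{cl:tw}
Suppose that, in a tame graph, every ball whose radius $r$ is a power of two has load at most $mr$. Then the treewidth is at most a function $t_0(m,\theta,\lambda)$.
\end{claim}

\begin{proof}
Let $s=\lceil6m+(8/\theta)^D\rceil$, and let $A$ be any set of $2\lambda^2(s+1)$ vertices. Take a smallest ball $B(x,r)$ that contains at least $s+1$ points of $A$; then $r>0$. The ball $B(x,2r)$ is covered by $\lambda^2$ balls of radius $r/2$, so it contains at most half of $A$. The load of $B(x,3r)$ is at most $6mr$. Claim~\ref{cl:cut} gives a ball $U$ with a boundary $Z$ of size at most $s$. After deleting $Z$, each component $C$ lies inside or outside $U$, so $|A\cap C|\le|A|-s-1$.

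Now use the standard recursion of Robertson and Seymour~\cite{rs} to build a tree decomposition with $A$ in its root bag. Take $A\cup Z$ as that bag. For each component $C$, recurse on the subgraph induced by $C\cup Z$ with the set $(A\cap C)\cup Z$, padded to size $|A|$. Use a single bag if there are too few vertices to pad. Each subgraph inherits the hypothesis and misses a vertex of $A$, so the recursion ends. All bags have size at most $|A|+s$.
\end{proof}

Let $q$ be sufficiently large in terms of $\theta$ and $\lambda$, and let $t=t_0(\lambda^4q,\theta,\lambda)+1$. For a tame graph $\Gamma$, we recursively find a partition $\Pi$ of cost at most $8\theta|\Gamma|$ such that $\Gamma/\Pi$ has treewidth at most $t$. Call a ball \emph{dense} if its radius $r$ is a power of two and its load exceeds $qr$. If no ball is dense, the partition into singletons works, by Claim~\ref{cl:tw}.

Otherwise let $B(x,r)$ be a dense ball of smallest radius. Cover $B(x,3r)$ by $\lambda^4$ balls of radius $r/4$. An edge in $B(x,3r)$ of length at most $r/4$ lies in one of the concentric balls of radius $r/2$, and these are not dense. The ends of longer edges have $h\geq\theta r/4$, so the number of longer edges in $B(x,3r)$ depends only on $\theta$ and $\lambda$. For large $q$ their total length is at most $qr/2$. Hence $B(x,3r)$ has load at most $\lambda^4qr$.

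By Claim~\ref{cl:cut}, some ball $U$ with $B(x,r)\subseteq U\subseteq B(x,2r)$ has a boundary $Z$ of size at most $2\lambda^4q$. The graph $\Gamma[U]$ satisfies Claim~\ref{cl:tw} with $m=\lambda^4q$. For radii below $r$ this follows from the choice of $r$, and for the other radii from $|\Gamma[U]|\le\lambda^4qr$.

Let $\xi=\theta/(4\lambda^4)$. Join each point of $Z$ to a $\xi r$-net of $Z$, and join the net points by a tree. The total length is at most $\xi r|Z|+4r(8/\xi)^D$, which is at most $\theta qr$ for large $q$. Replacing these edges by tame paths gives a connected tame graph $F$ that contains $Z$, with $|F|\le2\theta qr$. If $Z$ is empty, let $F$ be empty. Form $\Gamma'$ from $\Gamma$ by deleting the edges inside $U$ and then adding $F$. Then $|\Gamma'|\le|\Gamma|-qr/2$.

Recursively find a partition $\Pi'$ for $\Gamma'$. Merge all parts that meet $F$ to get $\Pi''$, and then split off each point of $U\setminus Z$ as a singleton to get $\Pi$. The cost of $\Pi$ is at most $8\theta|\Gamma'|+2|F|\le8\theta|\Gamma|$.

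The graph $\Gamma/\Pi$ is a union of two graphs that share at most one vertex, the part containing $Z$. The first is formed by the edges not inside $U$. These avoid $U\setminus Z$, so they form a subgraph of $\Gamma'/\Pi''$, which is a minor of $\Gamma'/\Pi'$ because $F$ is connected. The second is $\Gamma[U]$ with $Z$ identified to one vertex, and this identification raises the treewidth by at most one. Both graphs have treewidth at most $t$, and hence so does $\Gamma/\Pi$.

A dense ball contains an edge, so $r\ge\rho/2$. Each step therefore shortens the graph by at least $q\rho/4$, and there are $O(|X|^2/\theta)$ steps. Each step examines polynomially many balls.
\end{proof}

Apply Lemma~\ref{lem:contract} to the graph $G$ on $H$. By~\eqref{eq:light}, a bounded value of $1/\theta$ gives a partition $\Pi$ of $H$ of cost at most $\eps\,\OPT$ such that $G/\Pi$ has bounded treewidth.

\subsection{The Dynamic Program}

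A \emph{service} for a district is a set of blocks that contains each of its clients exactly once. Each block must have between $1$ and $k$ clients, all from the district, and must end at ports of the district. The \emph{pattern} of a service is a multigraph on the ports. Two distinct ports are joined by no edge if no block joins them, by one edge if an odd number of blocks do, and by two edges otherwise. A pattern has the same connected components and degree parities as its service. Each district has a bounded number of patterns.

\begin{lemma}\label{lem:ip}
Given a district and a pattern, we can find a cheapest service with that pattern, or decide that none exists, in time $O^*(N^{O(1)})$.
\end{lemma}

\begin{proof}
The \emph{shape} of a block consists of its ends and the sequence of the types of its clients. There are a bounded number of shapes. By (P3) the cost of a block depends only on its shape, and it can be computed as in~\eqref{eq:pairs}. Use a nonnegative integer variable for the number of blocks of each shape. Require that each type occur as often as it has clients. For two distinct ports, require the number of blocks joining them to be $0$, $1+2y$ or $2+2y$, according to the pattern, where $y\geq0$ is a further integer variable. This integer program has a bounded number of variables and constraints. The algorithms of Lenstra and Kannan~\cite{lenstra,kannan} solve an integer program with $v$ variables in time $f(v)$ times a fixed polynomial in its size. We then fill the blocks with clients of the prescribed types.
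\end{proof}

Regard each district and each edge of $G_0$ as an \emph{item} with a bounded list of \emph{options}. The options of a district are its feasible patterns, priced by Lemma~\ref{lem:ip}. The options of an edge are zero, one or two copies of it, priced by their length. A choice of one option per item is \emph{$\Pi$-feasible} if the union of the chosen multigraphs, after identifying each part of $\Pi$, is connected on all the parts and has even degrees.

Every $k$-local plan gives a $\Pi$-feasible choice of no greater cost. By Theorem~\ref{thm:local}, the cheapest $\Pi$-feasible choice costs at most $\OPT(J)+O(\eps)\OPT$.

\begin{lemma}\label{lem:dp}
A cheapest $\Pi$-feasible choice can be found in time $O^*(N^{O(1)})$.
\end{lemma}

\begin{proof}
Compute a rooted binary tree decomposition of $G/\Pi$ of bounded width, with a nonempty root bag~\cite{bodlaender}. The vertices of an item form a clique in $G/\Pi$, so they lie in a common bag. Assign the item to one such bag. A subproblem is specified by
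\begin{enumerate}
\item a node of the decomposition;
\item a degree parity for each vertex of its bag;
\item a partition of its bag into connected components.
\end{enumerate}
It asks for the cheapest choice of options for the items assigned at or below the node that realizes these parities and components. Every vertex that occurs only below the node must have even degree and be connected to the bag. No other item touches such a vertex.

To solve a node, combine the states of its children, and then add its own items one at a time. Parities add modulo two, and components that share a vertex are merged. When a vertex leaves the bag, reject the state if its degree is odd or if its component has no other vertex in the bag. At the root, require even parities and a single component. Every table has a bounded number of entries.
\end{proof}

\subsection{Extracting a Near-Optimal Ordering}

Take the cheapest $\Pi$-feasible choice and replace each pattern by its cheapest service. This gives a multiset of blocks that contains every client once. It may fail to be a plan only because of the identifications made by $\Pi$.

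Consider a part $P$ of $\Pi$. It has even degree after identification, so an even number of its hubs have odd degree. A minimum spanning tree of $P$ therefore contains an edge set whose odd-degree vertices are exactly these hubs. Add those edges once, as links, and add the other tree edges twice. Now $P$ is connected and all its degrees are even. Over all parts, the added length is at most twice the cost of $\Pi$, which is at most $2\eps\,\OPT$.

We obtain a plan, and hence an ordering of $J$, of cost at most $\OPT(J)+O(\eps)\OPT$. Theorem~\ref{thm:regular} converts it to an ordering of the input of cost $(1+O(\eps))\OPT$. All parameters depend only on $\eps$ and $\lambda$, so the algorithm does not need to know $\OPT$. Every step is deterministic and takes time $O^*(N^{O(1)})$. Together with Theorem~\ref{thm:few}, and after rescaling $\eps$, this proves our main result.

\begin{theorem}\label{thm:main}
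Let $X$ be a finite metric space with doubling constant $\lambda$. Let the clients be independent, with arbitrary activation probabilities and arbitrary location distributions on $X$. For every $\eps>0$, a deterministic algorithm finds an ordering of expected length at most $(1+\eps)\OPT$ in time $f(\eps,\lambda)N^{O(1)}$, where $N$ is the input size and $f$ is computable. In particular, the a priori TSP has a PTAS in the plane and in every Euclidean space of fixed dimension.
\end{theorem}

\noindent\emph{Remarks:} (1) The function $f$ grows very quickly, and we have not tried to optimize it. (2) Under Almost-ETH, the best ratio in general metrics is at least $2$, while the best known randomized ratio is $3.1$~\cite{bnpv}. We do not know where the threshold lies. (3) Property (P2) relies on the packing bound, so our proof does not cover shortest-path metrics of planar graphs.

\end{document}
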